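\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Ha}{{\mathcal H}}
\newcommand{\St}{{\mathcal S}}
\newcommand{\Wi}{{\mathcal W}}
\newcommand{\bB}{{\mathbf B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\sing}{sing}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Stable varifolds without a monotonicity formula]{A regularity theory for stable codimension 1 integral varifolds without a monotonicity formula}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Wickramasekera's regularity and compactness theory for stable codimension 1 integral varifolds from the area integrand to a neighborhood of it in the space of even anisotropic integrands. Nothing is assumed about the size of the singular set. The only structural assumption is that there are no classical singularities, that is, no $C^{1,\alpha}$ junctions of hypersurfaces-with-boundary.

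In every dimension and for every multiplicity we prove a Sheeting Theorem and a Minimum Distance Theorem. It follows that such an $n$-varifold is smooth if $n\le 6$ and has a singular set of dimension at most $n-7+\gamma$ if $n\ge7$, and that the class is compact. The size of the neighborhood depends on $n$, $\alpha$, $\gamma$ and a bound on the mass (on the mass ratios if $n\ge 8$). The integrands in question have in general no monotonicity formula, and the $L^2$ estimates underlying the isotropic theory are not available. We replace them by a blow-up argument in which all smaller scales are normalized at once.
\end{abstract}
\maketitle

\section{Introduction}

Let $F$ be an even elliptic integrand on $\R^{n+1}$, and give a hypersurface $M$ with unit normal $\nu$ the energy $\int_M F(\nu)\,d\Ha^n$. We are concerned with the following question.

\emph{If an integral varifold is stationary for this energy and stable on its regular part, are junctions the only obstruction to its regularity?}

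By a junction, or \emph{classical singularity}, we mean a point near which the support consists of $C^{1,\alpha}$ hypersurfaces-with-boundary that meet along their common boundary and are not all tangent to one hyperplane. Junctions do occur, as two crossing hyperplanes show.

For the area integrand the question was answered by Wickramasekera \cite{W}. In the absence of junctions the singular set has dimension at most $n-7$. This removed the a priori hypothesis on the size of the singular set from the theory of Schoen and Simon \cite{SS}, and it is the regularity theorem behind the Allen--Cahn construction of minimal hypersurfaces.

The proof in \cite{W} depends on the exact form of the monotonicity formula. That formula yields the Hardt--Simon inequality, the $L^2$ estimates of Simon \cite{Si}, and the non-concentration of tilt. Allard \cite{A74} showed that such a formula holds only for linear images of the area integrand. Moreover, closeness of $F$ to the area does not give an approximate formula with summable errors, because the error is the same at every scale. We prove that the theory nevertheless survives.

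\medskip
\noindent{\sc Regularity and Compactness Theorem.} \emph{Let $\gamma\in(0,1)$ and $\Lambda<\infty$, and let $F$ be sufficiently close to the area integrand in $C^4$. Let $V$ be an $F$-stationary, stable integral $n$-varifold in a ball of $\R^{n+1}$, with no classical singularities and with normalized mass at most $\Lambda$. If $n\ge8$, assume that all its mass ratios are at most $\Lambda$. Then in the concentric ball of half the radius $V$ is smooth if $n\le6$, and its singular set has dimension at most $n-7+\gamma$ if $n\ge7$. The class of such varifolds is compact there.}
\medskip

The precise statement is Theorem \ref{main}. A classical singularity lies on an $(n-1)$-dimensional manifold of singular points, so we obtain the following.

\medskip
\noindent{\sc Corollary.} \emph{For $F$-stationary, stable integral varifolds obeying these mass bounds, the same conclusions hold if $\Ha^{n-1}(\sing V)=0$.}
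\medskip

The exponent $n-1$ cannot be increased, because of crossing hyperplanes. The number $n-7$ cannot be decreased, because the area integrand is allowed.

Earlier regularity results for anisotropic energies concern minimizers, multiplicity one, or hypersurfaces that are already known to be almost smooth. Almgren, Schoen and Simon \cite{ASS} treated minimizers, including those of integrands close to the area. Allard proved a multiplicity one regularity theorem \cite{A86} and an anisotropic counterpart of the Schoen--Simon estimate \cite{A83}. The lower density bound assumed in \cite{A86} now follows from the anisotropic Michael--Simon inequality \cite{DP,FT,DGPR}; see also \cite{DFT}. For integrands close to the area, curvature estimates for smooth stable hypersurfaces in low dimensions are due to Winklmann \cite{Wk} and to Chodosh and Li \cite{CL}, and De Rosa and Halavati \cite{DH} remove isolated singularities when $n\le5$. Anisotropic min-max constructions are carried out in \cite{DDL,DRP}. We know of no earlier theorem for an integrand without a monotonicity formula that allows both arbitrary multiplicity and an arbitrary singular set.

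Our result has limits. It is perturbative: the case of an arbitrary elliptic integrand remains open. For $n\ge8$ we have to assume the bound on mass ratios, which for the area is automatic. We also use the main theorem of \cite{W}, and do not reprove it.

\medskip
\noindent{\bf Outline of the method.} As in \cite{W}, we prove a Sheeting Theorem and a Minimum Distance Theorem together, by induction on density. A compactness argument based on \cite{W} controls $V$ on any bounded range of scales. The difficulty is that over an unbounded range the density, the tangent planes and the angles may drift. Two results prevent this, and neither uses stability.

The first (Sections \ref{decay} and \ref{production}) concerns a varifold close to a union of half-hyperplanes. Suppose it is a junction of Lipschitz graphs down to some scale $\sigma$. We prove that its excess decays, up to an error $(\sigma/s)^{1/2}$ at scale $s$. We normalize by a weighted supremum of the excess over all smaller boxes, which makes the blow-ups continuous up to the junction. The decay stops the drift, so $\sigma$ can be lowered to $0$, and a classical singularity appears. The same argument covers very small angles, after a vertical stretching.

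The second (Section \ref{flat}) concerns a varifold that is flat at all scales about its singular points. Its normal then has small bounded mean oscillation. The John--Nirenberg inequality excludes concentration of tilt, so the blow-ups are Lipschitz and have a monotone frequency function. They are therefore linear or piecewise linear. In the first case flatness improves. In the second the first result gives a classical singularity.

The reflection argument for the linearized junction problem goes back to Simon \cite{Si}, and it is used in \cite{W,MW}. The frequency function is Almgren's \cite{Al}. Blowing up a weighted supremum is in the spirit of \cite{Si2}. The concluding use of the Hopf lemma follows \cite{W}.

\section{Notation}

Fix $n\ge2$ and $\alpha\in(0,1)$. Open balls of $\R^{n+1}$ are written $B_r(x)$, and those of $\R^n$ or $\R^{n-1}$ are written $D_r(\cdot)$. We write $x=(x^1,x')=(z,y)$, where $z=(x^1,x^2)$, and $\pi(x)=x'$. The support of $\|V\|$ is $\spt V$, its smoothly embedded part is $\reg V$, and $\sing V=\spt V\setminus\reg V$.

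An \emph{integrand} is an even, positively $1$-homogeneous function $F$ on $\R^{n+1}$ that is smooth away from $0$. We put $[F]=\|F-1\|_{C^4(\mathbf S^n)}$, and always assume $[F]$ to be small depending on $n$. A varifold $V$ in an open set $U$ is \emph{$F$-stationary} if
\begin{equation}\label{fv}
\int\big(F(\nu)\dv X-\nu\cdot DX\,\nabla F(\nu)\big)\,dV=0\qquad\text{for all }X\in C^1_c(U;\R^{n+1}).
\end{equation}
The multiplicity is then locally constant on $\reg V$. A graph $x^1=u(x')$ contained in $\reg V$ solves $\dv Df(Du)=0$, where $f(p)=F(1,-p)$. ``Stationary'' without a prefix refers to the area.

A \emph{book} is a stationary cone $\sum_{j=1}^m|H_j|$, where the \emph{pages} $H_j$ are half-hyperplanes with a common boundary (the \emph{axis}) and do not all lie in one hyperplane. Its density is $m/2$. By stationarity every page has multiplicity less than $m/2$.

For $x\in\spt V$ let $r_V(x)$ be the supremum of the $r$ such that $B_r(x)\subset U$ and $\spt V\cap B_r(x)$ is smooth with $|A|\le1/r$. It is $0$ on $\sing V$. We say that $V_k\to W$ \emph{smoothly} near a point if $r_{V_k}$ is bounded below there. The $V_k$ are then locally sums of ordered graphs converging in $C^2$. By elliptic estimates and the strong maximum principle,
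\begin{equation}\label{usc}
r_W(x)\ge\limsup_{k\to\infty} r_{V_k}(x_k)\qquad\text{if }x_k\in\spt V_k,\ x_k\to x\in U .
\end{equation}

\section{Statement of the main theorems}

A point $x$ is a \emph{classical singularity} of $V$ if, near $x$, $\spt V$ is a finite union of embedded $C^{1,\alpha}$ hypersurfaces-with-boundary that meet only along a common $C^{1,\alpha}$ boundary containing $x$, and whose tangent half-hyperplanes at $x$ do not all lie in one hyperplane.

\medskip
\noindent{\bf The class $\St_\alpha(F)$} consists of the integral $n$-varifolds $V$ with the following properties.
\begin{itemize}
\item[($\St1$)] {\sc Stationarity:} $V$ is $F$-stationary.
\item[($\St2$)] {\sc Stability:} for all $\zeta\in C^1_c(\reg V)$,
\[
\int \operatorname{tr}\big(D^2F(\nu)A^2\big)\,\zeta^2\,d\|V\|\le\int D^2F(\nu)(\nabla\zeta,\nabla\zeta)\,d\|V\| .
\]
\item[($\St3$)] {\sc Structural hypothesis:} $V$ has no classical singularities.
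\end{itemize}
Condition ($\St2$) says that the second variation is non-negative on $\reg V$. Condition ($\St3$) is implied by the $\alpha$-Structural Hypothesis of \cite{W}.

\begin{theorem}[{\sc Regularity and Compactness Theorem}]\label{main}
Given $\Lambda<\infty$ and $\gamma\in(0,1)$, there are $\eps>0$ and $C<\infty$, depending only on $n,\alpha,\Lambda,\gamma$, with the following property. Let $[F]\le\eps$, and let $V\in\St_\alpha(F)$ be a varifold in $B_2(0)$ with $\|V\|(B_2(0))\le\Lambda$. If $n\ge8$, assume also that $\|V\|(B_r(x))\le\Lambda r^n$ for all $B_r(x)\subset B_2(0)$.
\begin{itemize}
\item[(a)] If $n\le6$, then $V$ is smooth in $B_1(0)$, with $|A|\le C$.
\item[(b)] If $n\ge7$, then for every $\rho\in(0,1)$ the set $\{r_V\le\rho\}\cap B_1(0)$ is covered by $C\rho^{-(n-7+\gamma)}$ balls of radius $\rho$. In particular $\sing V\cap B_1(0)$ has dimension at most $n-7+\gamma$.
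\item[(c)] For fixed $F$, every sequence of such varifolds has a subsequence converging in $B_1(0)$ to a member of $\St_\alpha(F)$, smoothly on the regular part of the limit.
\end{itemize}
\end{theorem}

The next two theorems require only a bound on the total mass, in all dimensions.

\begin{theorem}[{\sc Sheeting Theorem}]\label{sheet}
Given $\Lambda$, there are $\eps$ and $C$, depending only on $n,\alpha,\Lambda$, with the following property. Let $[F]\le\eps$, and let $V\in\St_\alpha(F)$ be a varifold in $B_2(0)$ with mass at most $\Lambda$ and $0\in\spt V\subset\{|x^1|\le\eps\}$. Then over $D_1(0)$ the varifold $V$ is the sum of the graphs of smooth functions $u_1\le\dots\le u_q$, and
\[
\|u_j\|_{C^2(D_1(0))}\le C\Big(\int|x^1|^2\,d\|V\|\Big)^{1/2}.
\]
\end{theorem}

\begin{theorem}[{\sc Minimum Distance Theorem}]\label{mind}
Given $\Lambda$ and a book $\bB$, there is $\eps>0$ with the following property. If $[F]\le\eps$ and $V\in\St_\alpha(F)$ has mass at most $\Lambda$ in $B_2(0)$, then the Hausdorff distance between $\spt V\cap B_1(0)$ and $\spt\bB\cap B_1(0)$ is at least $\eps$.
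\end{theorem}

We use the isotropic theory in the following form. Let $\Wi_\alpha$ be the class of integral varifolds that are stationary and stable for the area and satisfy the $\alpha$-Structural Hypothesis of \cite{W}. That is, no \emph{singular} point has a neighborhood in which the support is a finite union of $C^{1,\alpha}$ hypersurfaces-with-boundary meeting only along a common boundary through the point, whether tangentially or not.

\begin{theorem}[{\cite[Theorems 3.1 and 3.3]{W}}]\label{wick}
The singular set of a member of $\Wi_\alpha$ is empty if $n\le6$, is discrete if $n=7$, and has Hausdorff dimension at most $n-7$ if $n\ge8$. A locally mass-bounded limit of members of $\Wi_\alpha$ belongs to $\Wi_\alpha$. If the limit is a multiple of a hyperplane, the convergence is smooth.
\end{theorem}

\section{Preliminary estimates}

The following lower bound is known for each fixed $F$. We need it with a constant independent of $F$.

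\begin{lemma}\label{lower}
Let $V$ be an $F$-stationary integral varifold in $U$. Then $\|V\|\ge\Ha^n$ on $\spt V$, and $\|V\|(B_r(x))\ge c(n)r^n$ whenever $x\in\spt V$ and $B_r(x)\subset U$.
\end{lemma}

\begin{proof}
Put $S=\spt V$. The Michael--Simon inequality holds for convex integrands in codimension one \cite{FT}, and it implies that $\|V\|$ has lower density at least $c(F)>0$ at every point of $S$ \cite{DP}. Hence $\|V\|$-null subsets of $S$ are $\Ha^n$-null. Since $V$ is integral, the first claim follows.

Let $p\in B_{r/5}(x)\setminus S$ and $d=\dist(p,S)$. We show that
\begin{equation}\label{abp}
\Ha^n(S\cap B_{4d}(p))\ge c(n)d^n .
\end{equation}
After a similarity we may take $d=1$, $p=e_1$ and $0\in S$. For $|x'|\le1/2$ let $u(x')$ be the larger of $-1$ and $\sup\{t\le1:(t,x')\in S\}$. Then $u$ is upper semicontinuous, $u(0)=0$ and $u\le|x'|^2$. By the maximum principle of Solomon and White \cite{SoW}, $u$ is a viscosity subsolution of $\dv Df(Du)=0$.

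Slide the paraboloids $8|x'-\xi|^2+\mathrm{const}$, with $|\xi|\le1/20$, down until they touch $u$. They touch at points where $|x'|<1/8$ and $u>-1$. The equation is uniformly elliptic for bounded gradients, so by the ABP measure estimate \cite{Sa} the contact set has measure at least $c(n)$. It lies in $\pi(S\cap B_4(p))$, which proves \eqref{abp}.

The set $S$ is Lebesgue null. Vitali's lemma therefore gives disjoint balls $B_{4d_i}(p_i)\subset B_r(x)$ of this kind with $\sum d_i^{n+1}\ge cr^{n+1}$. Hence $\sum d_i^n\ge cr^n$.
\end{proof}

\begin{lemma}\label{cpt}
Let $[F_k]\to0$, and let $V_k$ be $F_k$-stationary integral varifolds with locally bounded mass. Then a subsequence converges to a stationary integral varifold $W$, and the supports converge locally in Hausdorff distance.
\end{lemma}

\begin{proof}
Any limit $W$ is stationary by \eqref{fv}. Lemma \ref{lower} gives convergence of the supports and a lower density bound for $W$. So $W$ is rectifiable, by Allard's theorem \cite{A72}.

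Integrality follows as in \cite{DR}. At almost every point $W$ has a tangent plane, of multiplicity $\theta$ say. After rescaling and taking a diagonal sequence we may assume $V_k\to\theta|\{x^1=0\}|$. Horizontal fields in \eqref{fv} show that $\mu_k=\pi_\#\|V_k\|$ satisfies $D\mu_k=\dv E_k$, where the $E_k$ are measures whose total variation tends to $0$ locally. Allard's strong constancy lemma (\cite{A86}; see also \cite[Lemma 3.2]{DDG}) says that non-negative measures with this property converge locally in total variation. So the integer-valued densities of $\pi_\#(|\nu_1|\,\|V_k\|)$ converge to $\theta$ in $L^1_{\rm loc}$.
\end{proof}

We also need Allard's tilt inequality \cite{A86}. For a unit vector $e$ and $\zeta\in C^1_c(U)$,
\begin{equation}\label{cacc}
\int\zeta^2\big(1-(\nu\cdot e)^2\big)\,d\|V\|\le C\int|D\zeta|^2\big((x-x_0)\cdot e\big)^2\,d\|V\| .
\end{equation}
To prove it, take $X=\zeta^2\,((x-x_0)\cdot e)\,\nabla F(e)$ in \eqref{fv}. The coefficient of $\zeta^2$ is
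\[
F(\nu)F(e)-(\nu\cdot\nabla F(e))(e\cdot\nabla F(\nu))\ge c\big(1-(\nu\cdot e)^2\big).
\]
The coefficient of $D\zeta$ vanishes at $\nu=\pm e$, so the remaining term can be absorbed.

\section{A decay estimate for junctions of graphs}\label{decay}

Fix $K_0\ge1$ and bases $(\tau_j,n_j)$ of $\R^2$, $j=1,\dots,m$, such that the $n_j$ span $\R^2$. An \emph{$\eta$-junction} over a ball $D\subset\R^{n-1}$ of radius $R$ consists of $\eta$-Lipschitz maps $\varphi:D\to\R^2$ and $\sigma:D\to(0,\infty)$, together with smooth functions $u_j$ on the sets
\[
\Omega_j=\{(t,y):y\in D,\ \sigma(y)\le d<R\},\qquad d=t-\tau_j\cdot\varphi(y).
\]
We call $\{d=\sigma\}$ the \emph{lower edge}. Two conditions are imposed.

\begin{itemize}
\item[(J1)] $|Du_j|\le\eta$, and $|u_j-n_j\cdot\varphi|\le\eta\sigma$ on the lower edge. Also $u_j$ solves an equation $a^{il}D_{il}u_j=0$ with $|a-I|\le\eta$.
\item[(J2)] There are maps $\Phi_j$ and $\Psi_j$ of $p=(p_t,p_y)$, $|p|\le1$, with values in $\R^2$ and $\R^2\otimes\R^{n-1}$ and with $C^2$ norms at most $K_0$. They satisfy $|D\Phi_j(0)p-p_tn_j|\le\eta|p|$ and $|\Psi_j(0)|\le\eta$. Whenever $D_r\subset D$, $r\ge\sup_{D_r}\sigma$, $\chi\in C^1_c(D_r)$ and $\{\rho_j\}\times\spt\chi\subset\Omega_j$, we have
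\begin{multline*}
\Big|\sum_j\int\chi\,\Phi_j(Du_j(\rho_j,y))\,dy-\sum_j\int_{\Omega_j\cap\{t<\rho_j\}}\Psi_j(Du_j)D\chi\Big|\\
\le K_0\,r^{n-1}\sup_{D_r}\sigma\,\sup|D\chi| .
\end{multline*}
\end{itemize}
Condition (J2) expresses balance of forces, with an error caused by an unknown core of width $\sigma$. The definition is invariant under translation, dilation and restriction to smaller balls.

An \emph{affine junction} is a family of functions
\[
\ell_j(t,y)=n_j\cdot\psi(y)+a_j\big(t-\tau_j\cdot\psi(y)\big),
\]
where $\psi:\R^{n-1}\to\R^2$ is affine and $a_j\in\R$. Let $D_s(y)\subset D$ and $s\ge2\sup_{D_s(y)}\sigma$. The \emph{box} $(y,s)$ is the part of the $\Omega_j$ lying over $D_s(y)$ on which $d<s$. Define the excess
\[
e(y,s)=\inf_\ell\ s^{-1}\max_j\ \sup_{\text{box }(y,s)}|u_j-\ell_j| .
\]
Taking $\psi\equiv\varphi(y)$ and $a_j=0$ shows that $e\le C\eta$. If the error of $\ell$ is $O(\eta)$, then $a_j$ and $D\psi$ are $O(\eta)$, because the $n_j$ span $\R^2$.

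\begin{lemma}\label{junction}
For each $\beta\in(0,1)$ there are $\eta>0$ and $C<\infty$ such that every $\eta$-junction over $D_R(y)$ satisfies, with $\bar\sigma=\sup\sigma$,
\[
e(y,s)\le C\Big((s/R)^\beta e(y,R)+(\bar\sigma/s)^{1/2}\Big)\qquad\text{for }2\bar\sigma\le s\le R .
\]
\end{lemma}

\begin{proof}
Take $D=D_1(0)$ and put $E=e(0,1)$. For $2\bar\sigma\le s\le1-|y|$ let
\[
w(y,s)=E\,s^\beta(1-|y|)^{-1-\beta}+(\bar\sigma/s)^{1/2}.
\]
Let $L=\sup e/w$, which is finite. It suffices to bound $L$.

Suppose instead that $\eta\to0$ and $L\to\infty$ along a sequence, whose index we suppress. Choose $(y_0,s_0)$ with $M:=e(y_0,s_0)\ge Lw(y_0,s_0)/2$. Then $M\le C\eta\to0$ and $\bar\sigma/s_0=o(M^2)$. Since $e(y,s)\le E/s$, also $s_0/(1-|y_0|)\to0$.

Translate and dilate so that $y_0=0$, $s_0=1$ and $\varphi(0)=0$. Now $\bar\sigma=o(M^2)$, and
\begin{equation}\label{allscales}
e(y,s)\le CM\max\{s^\beta,s^{-1/2}\}
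\end{equation}
for $s\ge2\bar\sigma$, with $|y|$ and $s$ in ranges that exhaust all bounded sets.

\emph{Compactness.} Let $\ell$, with parameters $(\psi,a)$, have error at most $2M$ on the box $(0,1)$. Put $v_j=(u_j-\ell_j)/M$. Compare nearly optimal affine junctions along chains of boxes of doubling size. By \eqref{allscales}, $|v_j|\le CR^{1+\beta}$ on the box $(0,R)$ for $R\ge1$. For bounded $y$ and $s\le2$, the gradients of the junction chosen for $(y,s)$ differ from $D\ell_j$ by $O(Ms^{-1/2})$.

The difference between $u_j$ and an affine function solves the equation in (J1). Interior gradient estimates therefore give, on bounded sets,
\begin{equation}\label{grad}
|Dv_j|\le Cd^{-1/2}\qquad\text{where }d\ge2\bar\sigma .
\end{equation}
Across the remaining layer $v_j$ varies by $O(\bar\sigma/M)=o(1)$. So a subsequence of the $v_j$ converges uniformly on bounded sets, and in $C^1_{\rm loc}(\{t>0\})$. The limits, still written $v_j$, are harmonic in $\{t>0\}$, continuous on $\{t\ge0\}$, and of growth at most $R^{1+\beta}$.

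\emph{Boundary values.} On the lower edge,
\[
u_j-\ell_j=(n_j-a_j\tau_j)\cdot(\varphi-\psi)+O(\bar\sigma).
\]
Since the $n_j$ span $\R^2$, the maps $(\varphi-\psi)/M$ converge locally uniformly to a map $\kappa$, and $v_j(0,y)=n_j\cdot\kappa(y)$.

\emph{Forces.} Fix $\chi$ with $\int\chi=0$, and use (J2) with all $\rho_j$ equal to $\rho\in(0,1)$. The constants $\Phi_j(D\ell_j)$ contribute nothing. So the first sum equals
\[
M\int\chi\,\partial_tU(\rho,y)\,dy+o(M),\qquad U=\sum_jv_jn_j .
\]
In the second sum, replace $Du_j$ by $D\ell_j$. By \eqref{grad} this costs $O(M\rho^{1/2})+O(\bar\sigma)$. What remains is
\[
\sum_j\Psi_j(D\ell_j)\int(\rho-\sigma-\tau_j\cdot\varphi)\,D\chi\,dy .
\]
Affine functions integrate to zero against $D\chi$. Also $\varphi-\psi=O(M)$ and $\Psi_j(D\ell_j)\to0$. Hence this expression is $o(M)$, and in the limit
\[
\Big|\int\chi\,\partial_tU(\rho,y)\,dy\Big|\le C_\chi\,\rho^{1/2}.
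\]
For any test function $\chi_0$, the derivative in $\rho$ of $\int\chi_0\,\partial_tU\,dy$ is $-\int U\Delta\chi_0\,dy$, which is bounded. It follows that $\partial_tU(\rho,\cdot)$ tends to a constant vector $c$ in the sense of distributions as $\rho\to0$.

\emph{Conclusion.} The even reflection of $U-ct$ is harmonic and of subquadratic growth, so it is affine. Since $U(0,y)=\big(\sum_j n_j\otimes n_j\big)\kappa(y)$, the map $\kappa$ is affine. Odd reflection of $v_j-n_j\cdot\kappa$ now gives
\[
v_j=n_j\cdot\kappa(y)+c_jt .
\]
The affine junction with parameters $(\psi+M\kappa,\ a_j+Mc_j)$ therefore has error $o(M)$ on the box $(0,1)$. This contradicts $e(0,1)=M$.
\end{proof}

\section{Production of classical singularities}\label{production}

In this section $[F_k]\to0$, and $V_k$ is an $F_k$-stationary integral varifold in a ball whose radius tends to infinity. We compare it with a model $\bB=\sum_{j=1}^m|H_j|$, where
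\[
H_j=\{(z,y):n_j\cdot z=0,\ \tau_j\cdot z>0\}.
\]
There are two cases.

\medskip
\noindent{\bf Case A.} $\bB$ is a book, each pair $(\tau_j,n_j)$ is orthonormal, and $\widetilde V_k=V_k$.

\medskip
\noindent{\bf Case B.} Here $m=2q$, $\tau_j=\pm(0,1)$ with $q$ indices of each sign, and $n_j=(1,-\lambda_j)$, where the $\lambda_j$ are not all equal. There are numbers $N_k\to0$ such that $|x^1|=O(N_k)$ on $\spt V_k$ in every bounded set. The mass ratios of $V_k$ in bounded sets are uniformly bounded, and $\nabla F_k(e_1)$ is parallel to $e_1$. We let $\widetilde V_k$ be the image of $V_k$ under $(x^1,x')\mapsto(x^1/N_k,x')$.

\medskip
We say that $\widetilde V_k$ is \emph{$\eps$-close in $B_s(p)$} if the following hold in that ball.
\begin{itemize}
\item[(i)] Its support lies within $\eps s$ of $p+\spt\bB$.
\item[(ii)] Outside the $\eps s$-neighborhood of the axis of $p+\bB$, it is the sum of $m$ graphs $n_j\cdot z=u_j(\tau_j\cdot z,y)$. The $j$th lies within $\eps s$ of $p+H_j$, and $|Du_j|\le\eps$.
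\item[(iii)] In Case A, its mass is at most $(m/2+\eps)\omega_ns^n$.
\end{itemize}

\begin{proposition}\label{produce}
Suppose that, for all $\eps$ and $R$, $\widetilde V_k$ is $\eps$-close in $B_R(0)$ for large $k$. Suppose also that the following holds along every subsequence.
\begin{itemize}
\item[(R)] Let $p_k$ be bounded and $s_k\to0$. Assume that, for every $\eps$ and every sufficiently large $R$, $\widetilde V_k$ is $\eps$-close in $B_{Rs_k}(p_k)$ for large $k$. Then along a further subsequence there are points $p_k'=p_k+O(s_k)$ such that, for every $\eps$ and every $R>0$, $\widetilde V_k$ is $\eps$-close in $B_{Rs_k}(p_k')$ for large $k$.
\end{itemize}
Then $V_k$ has a classical singularity for all large $k$.
\end{proposition}

\begin{proof}
Constants in this proof depend on the model and on the bounds in Case B. Fix $\beta\in(\alpha,1)$, a large constant $K_1$, and then a small $\eps_1>0$. Choose $\eps_k\to0$ so slowly that $\widetilde V_k$ is $o(1)$-close in $B_s((0,y))$, uniformly for $|y|\le1$ and $\eps_k/100\le s\le2K_1$. For $0<\lambda\le\eps_k$ put
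\[
\sigma_\lambda(y)=\lambda+\eps_k(|y|-\tfrac12)_+^2 ,
\]
and consider the following statement.

\begin{itemize}
\item[(G$_\lambda$)] There is an $\eps_1$-Lipschitz map $\varphi:\{|y|\le1\}\to\R^2$, with $|\varphi|\le\eps_1$, such that $\widetilde V_k$ is $\eps_1$-close in $B_s((\varphi(y),y))$ whenever $\sigma_\lambda(y)\le s\le K_1$.
\end{itemize}
It holds for $\lambda=\eps_k$, with $\varphi=0$. We shall show that (G$_\lambda$) implies (G$_{\lambda/2}$) for all $k$ beyond a threshold independent of $\lambda$. Assume (G$_\lambda$), and write $\sigma=\sigma_\lambda$.

\emph{Step 1: $\widetilde V_k$ is a junction.} A point of the support at distance $d\ge C\sigma(y)$ from $(\varphi(y),y)$ lies on one of the graphs in the ball of radius $2d$ about that point. Label the graphs belonging to the same page in increasing order. They then fit together into functions $u_j$ on the sets $\Omega_j$ of Section \ref{decay}, with $D=D_1(0)$.

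The rest of $\widetilde V_k$ near the axis, which we call the \emph{core}, lies in the balls $B_{C\sigma(y)}((\varphi(y),y))$. So the part of $V_k$ corresponding to the core over $D_r$ has mass at most $Cr^{n-1}\sup_{D_r}\sigma$, provided $r\ge\sup_{D_r}\sigma$. Condition (J1) holds with $\eta=C\eps_1$.

To check (J2), use in \eqref{fv} a field that equals $\chi(y)e$, $e\in\R^2$, on the core, and is cut off in $t$ on each sheet. On a sheet, the first variation along $\zeta(t,y)e$ has the form
\[
\int\big(\Phi_j(Du_j)\,\partial_t\zeta+\Psi_j(Du_j)D_y\zeta\big)\cdot e\ dt\,dy .
\]
It vanishes for compactly supported $\zeta$. We may therefore pass to sharp cut-offs at arbitrary levels $\rho_j$. It remains to compute $\Phi_j$ and $\Psi_j$ and to estimate the core.

In Case A, let $f(p)=F_k(n_j-p_t\tau_j,-p_y)$. Then
\[
\Phi_j=f_{p_t}n_j+(f-p_tf_{p_t})\tau_j,\qquad\Psi_j=(n_j-p_t\tau_j)\otimes f_{p_y}.
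\]
As $k\to\infty$, $f\to\sqrt{1+|p|^2}$ in $C^3$. In the limit $D\Phi_j(0)p=p_tn_j$ and $\Psi_j(0)=0$. The core contributes at most $C\sup|D\chi|$ times its mass.

In Case B, let $f(p)=F_k(1,-p)$, so that $Df(0)=0$. Put
\[
g(p)=N_k^{-2}\big(f(N_kp)-f(0)\big).
\]
Then $g\to|p|^2/2$ in $C^3_{\rm loc}$. Divide the identity for $e=e_1$ by $N_k$, and the identity for $e=e_2$ by $N_k^2$. The terms containing $f(0)$ cancel, because there are $q$ sheets on each side. For $\tau_j=\pm(0,1)$ we obtain
\[
\Phi_j=\pm\big(g_{P_2},\ g-P_2g_{P_2}\big),\qquad\Psi_j=(1,-P_2)\otimes g_{P_y},
\]
evaluated at $P=(P_2,P_y)=(\lambda_j\pm p_t,p_y)$. In the limit we again have $D\Phi_j(0)p=p_t(1,-\lambda_j)=p_tn_j$ and $\Psi_j(0)=0$.

On the core the field depends only on $y$. So the integrand of \eqref{fv} is $O(|\nu'||D\chi|)$ for $e=e_1$, and $O(|\nu'|^2|D\chi|)$ for $e=e_2$. By (G$_\lambda$), $V_k$ has height oscillation $O(N_k\sigma)$ over a disc of radius $C\sigma$ about a core point. By \eqref{cacc}, $\int|\nu'|^2\le CN_k^2\sigma^n$ there. This gives (J2) in both cases, with $K_0$ independent of $\eps_1$.

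\emph{Step 2: there is no drift.} Take $\eps_1$ so small that Lemma \ref{junction} applies. Choose $\vartheta\in(0,1)$ with $C\vartheta^\beta\le\vartheta^\alpha$, where $C$ is the constant of that lemma. On $D_s(y)$ we have $\sigma\le2\sigma(y)+2\eps_ks^2$. Hence
\[
e(y,\vartheta s)\le\vartheta^\alpha e(y,s)+C\big(\sigma(y)/s+\eps_ks\big)^{1/2}
\]
for $|y|\le7/8$ and $C\sigma(y)\le s\le1/8$.

Since $u_j\to0$ uniformly, $e(y,1/8)=o(1)$. So the sum of $e(y,s)$ over the scales $s=\vartheta^i/8\ge R\sigma(y)$ is $O(R^{-1/2})+o(1)$. This sum also controls the gradients of nearly optimal affine junctions at those scales. Therefore, for $R\sigma(y)\le s\le1/8$,
\[
|u_j-n_j\cdot\varphi(y)|\le\big(CR^{-1/2}+o(1)\big)s\qquad\text{on the box }(y,s).
\]
Combine this with interior estimates and with the bounds on the core. We find that, for any $\eps>0$, $\widetilde V_k$ is $\eps$-close in $B_s((\varphi(y),y))$ for all $R\sigma(y)\le s\le K_1$, provided $R$ and $k$ are large. This is uniform in $\lambda$ and in $|y|\le7/8$.

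\emph{Step 3: descent.} Step 2 gives the hypothesis of (R) at the points $(\varphi(y),y)$ and scales $\sigma(y)$. Arguing along sequences, we obtain $\eps_k'\to0$, independent of $\lambda$, with the following property. For $|y|\le1$ and $\sigma(y)/4\le s\le2K_1$ there is $z(y,s)$, within $s/10$ of $\varphi(y)$, such that $\widetilde V_k$ is $\eps_k'$-close in $B_s((z(y,s),y))$. For $|y|\ge7/8$, or $s\ge1/8$, we take $z=0$, which is possible by the choice of $\eps_k$.

Take two such balls of comparable radii $s$, the smaller centered well inside the larger. Their translates of $\bB$ are within $C\eps_k's$ of each other on the overlap. Since the $n_j$ span $\R^2$, so are their axes. Chaining gives
\[
|z(y,s)-z(\hat y,\hat s)|\le C\eps_k'\big(|y-\hat y|+s+\hat s\big).
\]
Let $\sigma'=\sigma_{\lambda/2}$, and choose a maximal family of points $y_i$ with $|y_i-y_l|\ge\sigma'(y_i)+\sigma'(y_l)$. The map $y_i\mapsto z(y_i,\sigma'(y_i))$ is $C\eps_k'$-Lipschitz. Extend it to a $C\eps_k'$-Lipschitz map $\varphi'$. Then $|\varphi'(y)-z(y,s)|\le C\eps_k's$ for $s\ge\sigma'(y)$. So $\varphi'$ satisfies (G$_{\lambda/2}$) when $k$ is large.

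\emph{Step 4: conclusion.} Fix a large $k$, let $\lambda\to0$, and pass to a uniform limit $\varphi$. Over $|y|<1/2$, $\widetilde V_k$ is the sum of $m$ Lipschitz graphs whose common boundary is the graph of $\varphi$. They form a junction for every constant $\sigma>0$.

Letting $\sigma\to0$ in Lemma \ref{junction} gives $e(y,s)\le Cs^\beta$ for $|y|\le1/4$ and $s\le1/4$. On the box $(y,s)$, the $u_j$ are thus within $Cs^{1+\beta}$ of an affine junction, and $\varphi$ is within $Cs^{1+\beta}$ of its parameter $\psi$. By Campanato's criterion and interior estimates, $\varphi$ is $C^{1,\alpha}$ and the $u_j$ are $C^{1,\alpha}$ up to the boundary.

Graphs belonging to different pages meet only along that boundary. Graphs belonging to the same page are ordered, so by the strong maximum principle they coincide or meet only there. Their tangent half-hyperplanes are close to the $H_j$, and so do not lie in one hyperplane. Hence $V_k$ has a classical singularity.
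\end{proof}

\section{Varifolds that are flat at all scales}\label{flat}

Fix an integer $q\ge1$. For $x\in\spt V$ let $b(x,s)$ be the least number such that $\spt V\cap B_s(x)$ lies within $b(x,s)\,s$ of a hyperplane $P(x,s)$ through $x$. We call $B_s(x)$ \emph{$\delta$-flat} if $b(x,s)\le\delta$ and
\[
\|V\|(B_s(x))\le(q+\tfrac14)\omega_ns^n,\qquad\|V\|(\overline B_{s/2}(x))\ge(q-\tfrac14)\omega_n(s/2)^n .
\]
These conditions pass to the limits of Lemma \ref{cpt}. We say that $V$ has \emph{property $(\mathrm F_\delta)$} in $U$ if every ball $B_s(x)\subset U$ with $x\in\spt V$ and $s>r_V(x)$ is $\delta$-flat.

\begin{theorem}\label{flatthm}
There are $\delta,\eps,c>0$, depending only on $n,q,\alpha$, with the following property. Let $[F]\le\eps$. Let $V$ be an $F$-stationary integral varifold in $U$ that has property $(\mathrm F_\delta)$ and no classical singularities. Then $\sing V=\emptyset$ and $r_V\ge c\dist(\cdot,\partial U)$.
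\end{theorem}

In this section $V$ is an $F$-stationary integral varifold with property $(\mathrm F_\delta)$, both $\delta$ and $[F]$ are small, and $Z=\sing V$. From now on the letter $z$ denotes points of $Z$.

\begin{lemma}\label{structure}
\begin{itemize}
\item[(a)] $r_V\ge c\dist(\cdot,Z\cup\partial U)$.
\item[(b)] Let $z\in Z$, $B_s(z)\subset U$ and $p\in P(z,s)\cap B_{s/2}(z)$. Then $\dist(p,\spt V)\le s/100$. If also $\dist(p,Z)\ge s/8$, then in $B_{cs}(p)$ the varifold $V$ is a sum of $q$ graphs over $P(z,s)$, each satisfying
\[
s^{-1}|u|+|Du|+s|D^2u|\le Cb(z,s).
\]
\item[(c)] The multiplicity of $V$ is $q$ at $\Ha^n$-almost every point of $Z$.
\end{itemize}
\end{lemma}

\begin{proof}
If (a) fails with $\delta_k\to0$ and $[F_k]\to0$, the usual point selection and a rescaling give varifolds with $r_{V_k}(0)=1$ and with $r_{V_k}\ge1/2$ on balls whose radii tend to infinity. The balls $B_s(0)$, $s>1$, are $\delta_k$-flat. So a subsequence converges smoothly to a multiple of a hyperplane. Then $r_{V_k}(0)\to\infty$, a contradiction.

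By Lemma \ref{cpt} and the constancy theorem, $V$ is as close as we wish to $q|P(z,s)|$ in $B_{3s/4}(z)$ when $\delta$ and $[F]$ are small. Together with (a) and elliptic estimates, this gives (b). Part (c) follows from the mass bounds, since the density is an integer almost everywhere.
\end{proof}

We record some consequences, valid on balls well inside $U$ that meet $Z$. The mass ratios of $V$ are bounded, by flatness and (b). By the first statement of (b), $P(z,s)$ and $P(z,2s)$ make an angle of at most $C(b(z,s)+b(z,2s))$.

We also have the following description of vertical fibers. Let $x'\in\R^n$, let $\pi z$ be a point of $\pi Z$ nearest to $x'$, and put $d=|x'-\pi z|$.
\begin{equation}\label{fiber}
\parbox{0.85\textwidth}{\emph{Suppose that $P(z,s)$ makes an angle of at most $1/10$ with $\{x^1=0\}$ for all admissible $s>d$. If $d=0$, then $z$ is the only point of $\spt V$ over $x'$. If $d>0$, then over a neighborhood of $x'$ the varifold $V$ is a sum of $q$ graphs.}}
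\end{equation}
Indeed, flatness confines the points of $\spt V$ at distance at least $d$ from $z$ to the cone $|x^1-z^1|\le\frac12|\pi x-\pi z|$. This settles the case $d=0$. If $d>0$, the fiber lies in $B_{2d}(z)$, and we apply (b) with $s=4d$ at the point of $P(z,s)$ over $x'$.

Given a hyperplane with normal $e$, we may make a linear change of variables, close to a rotation, which takes the hyperplane to $\{x^1=0\}$ and takes $\nabla F(e)$ to a vertical vector. The transformed integrand is still close to the area, and its gradient at $e_1$ is parallel to $e_1$. We call such coordinates \emph{adapted}. The facts just listed survive this change, up to inessential changes in the constants, and they are all we use below.

\begin{lemma}\label{blowup}
Let $V_k$ be as above, in balls $B_{R_k}(0)$, with $R_k\to\infty$, $[F_k]\to0$ and $0\in Z_k$. Suppose that $b(z,s)\le N_k\to0$ for all balls in $B_{R_k}(0)$ centered on $Z_k$. Suppose also that the coordinates are adapted, and that $|x^1|\le CN_k$ on $\spt V_k\cap B_1(0)$.

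Then, along a subsequence, the images of $\spt V_k$ under $(x^1,x')\mapsto(x^1/N_k,x')$ converge locally in Hausdorff distance to the union of the graphs of functions $l+w_1\le\dots\le l+w_q$. Here $l$ is linear and $\sum w_j=0$. Moreover one of the following holds.
\begin{itemize}
\item[(i)] $w=0$.
\item[(ii)] The zero set of $w$ is a hyperplane of $\R^n$ through $0$, and $w$ is linear on each side of it. Away from this hyperplane the stretched $V_k$ are sums of $q$ graphs converging in $C^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $N=N_k$, and choose the sign of $\nu=(\nu_1,\nu')$ so that $\nu_1\ge0$. The estimates below are made on bounded sets.

\emph{Step 1: the limit.} The plane $P(z,s)$ has tilt at most $CN(1+|\log s|)$. Hence, for $z\in Z_k$ and $x\in\spt V_k$,
\[
|x^1-z^1|\le CN|x-z|\big(1+\big|\log|x-z|\big|\big).
\]
Pass to a subsequence along which $\pi Z_k$ converges to a closed set $\Gamma\ni0$. By \eqref{fiber} and Lemma \ref{structure}(b), away from $\Gamma$ the stretched $V_k$ are sums of $q$ graphs converging in $C^2$ to harmonic functions $v_1\le\dots\le v_q$. The same lemma gives
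\begin{equation}\label{gap}
v_q-v_1\le C\dist(\cdot,\Gamma),
\end{equation}
with a constant valid on all of $\R^n$.

By the height bound, the $v_j$ extend continuously to $\Gamma$, where they agree, and the stretched supports converge to their graphs. Also $v_j(0)=0$, and $v_j=O(R\log R)$ on $D_R(0)$ for large $R$.

\emph{Step 2: the tilt does not concentrate.} We claim that
\begin{equation}\label{L4}
\int|\nu'|^4\,d\|V_k\|\le CN^4 .
\end{equation}
Consider a ball $B_s(x)$ centered on $\spt V_k$. If $s\ge c\dist(x,Z_k)$, it lies in a ball of comparable radius centered on $Z_k$. By \eqref{cacc}, the mean oscillation of the tangent plane on it is at most $CN$. For smaller $s$ the same bound follows from Lemma \ref{structure}(b).

The measure $\|V_k\|$ is Ahlfors regular, uniformly in $k$, by Lemma \ref{lower} and the bound on mass ratios. The mean of $|\nu'|$ at unit scale is $O(N)$ by \eqref{cacc}. So \eqref{L4} follows from the John--Nirenberg inequality for doubling measures.

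\emph{Step 3: counting sheets.} Let $\theta_k(x')$ be the number of points of $V_k$ over $x'$, counted with multiplicity. We claim that
\begin{equation}\label{count}
\int|\theta_k-q|\,dx'\le CN^4 .
\end{equation}
For $z\in Z_k$ let $s(z)$ be the supremum of the $s\le1$ for which $P(z,s)$ has tilt greater than $1/10$. Put $s(z)=0$ if there are none. By \eqref{cacc} and Lemma \ref{lower},
\[
\int_{B_{s(z)}(z)}|\nu'|^4\,d\|V_k\|\ge c\,s(z)^n .
\]
By flatness at larger scales, the part of $V_k$ over $D_{5s(z)}(\pi z)$ lies in $B_{10s(z)}(z)$.

Let $E$ be the union of the discs $D_{s(z)}(\pi z)$. Vitali's lemma and \eqref{L4} give $|E|+\|V_k\|(\pi^{-1}E)\le CN^4$. Outside $E$ we have $\theta_k=q$ almost everywhere, by \eqref{fiber} and Lemma \ref{structure}(c). This proves \eqref{count}. In particular $\pi_\#\|V_k\|$ converges to $q$ times Lebesgue measure.

\emph{Step 4: the average is linear.} In adapted coordinates,
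\begin{align*}
F_k(\nu)&=F_k(e_1)\nu_1+\big(\tfrac12+o(1)\big)|\nu'|^2+O(|\nu'|^3),\\
\nabla'F_k(\nu)&=\nu'+o(1)|\nu'|+O(|\nu'|^2).
\end{align*}
Let $\zeta\in C_c^\infty(\R^n)$. The fields $\zeta e_1$ and $x^1D\zeta$ in \eqref{fv} give, respectively,
\[
\int\nu'\cdot D\zeta\,d\|V_k\|=o(N),\qquad\int\big(x^1\Delta\zeta-\nu'\cdot D\zeta\big)\,d\|V_k\|=o(N).
\]
Thus $l=q^{-1}\sum v_j$ is harmonic. By its growth, it is linear.

Put $w_j=v_j-l$. We pass to coordinates adapted to the graph of $Nl$. They differ from the old ones by $O(N)$, and they replace $v_j$ by $w_j$. The map $w$ is harmonic off $\Gamma$, and by \eqref{gap} it is globally Lipschitz and vanishes on $\Gamma$. Testing the equation with truncations of $w_j$ gives
\begin{equation}\label{outer}
\Delta|w|^2=2|Dw|^2 .
\end{equation}

\emph{Step 5: inner variations.} Let $\mu$ be a weak limit of the measures $\pi_\#(N^{-2}|\nu'|^2\|V_k\|)$. By \eqref{L4}, $\mu$ is absolutely continuous. By \eqref{cacc},
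\[
\mu(D_r(x'))\le Cr^{n-2}\sup_{D_{2r}(x')}|w|^2 .
\]
At almost every point of $\Gamma$, $w$ is differentiable and has zero differential. Therefore $\mu(\Gamma)=0$.

Now use a horizontal field $\xi(x')$ in \eqref{fv}. By \eqref{count},
\[
\int\nu_1\dv\xi\,d\|V_k\|=\int(\theta_k-q)\dv\xi\,dx'=O(N^4).
\]
With \eqref{L4} and the expansions of Step 4, this leaves
\[
\int\big(\tfrac12|\nu'|^2\dv\xi-\nu'\cdot D\xi\,\nu'\big)\,d\|V_k\|=o(N^2).
\]
The convergence is smooth off $\Gamma$, and $\mu(\Gamma)=0$. We conclude that
\begin{equation}\label{inner}
\sum_j\int\big(\tfrac12|Dw_j|^2\dv\xi-Dw_j\cdot D\xi\,Dw_j\big)\,dx'=0 .
\end{equation}

\emph{Step 6: classification.} Suppose $w\not\equiv0$, and let $w(p)=0$. Put
\[
h(r)=r^{1-n}\int_{\partial D_r(p)}|w|^2,\qquad I(r)=\frac{r^{2-n}\int_{D_r(p)}|Dw|^2}{h(r)} .
\]
Almgren's computation uses only \eqref{outer} and \eqref{inner}. It shows that $h>0$, that $rh'/h=2I$, that $I$ is non-decreasing, and that $I$ is constant only if $w$ is homogeneous about $p$.

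Since $|w(x')|\le C|x'-p|$ for all $x'$, we have $I(0+)\ge1$ and $I(\infty)\le1$. So $w$ is homogeneous of degree one about each of its zeros. Its zero set is therefore a linear subspace, along which $w$ is invariant.

If this subspace had codimension at least two, it would be removable and $w$ would be harmonic. Then $w_q\ge0$ and $w_q(0)=0$ would force $w_q\equiv0$, and hence $w\equiv0$. So the subspace is a hyperplane. It contains $\Gamma$, and (ii) follows.
\end{proof}

\begin{lemma}\label{contract}
There is $K$ such that the following holds when $\delta$ and $[F]$ are small. Suppose that $V$ has no classical singularities, $z\in Z$ and $B_{Ks}(z)\subset U$. If $b\le N\le\delta$ for all balls in $B_{Ks}(z)$ centered on $Z$, then $b(z,s)\le N/2$.
\end{lemma}

\begin{proof}
Otherwise we obtain, after rescaling, a sequence as in Lemma \ref{blowup} with $b(0,1)\ge cN_k$. This excludes alternative (i), so (ii) holds. We may choose adapted coordinates in which $l=0$ and the zero set of $w$ is $\{x^2=0\}$. We are then in Case B of Section \ref{production}, with the graph of $w$ as the model. It is enough to verify (R), since Proposition \ref{produce} then gives a classical singularity.

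Let $p_k$ and $s_k$ be as in (R). Fix a small $\eps$ and a corresponding $R$. Then $Z_k$ has a point $z_k$ within $Rs_k$ of the unstretched center. For otherwise, by Lemma \ref{structure}(a), the sheets through the center would be ordered graphs over a disc of radius $cRs_k$. The difference between the top and bottom graphs would obey the Harnack inequality. But after stretching, this difference is $O(\eps Rs_k)$ at the center and of order $Rs_k$ at other points of the half disc.

The plane $P(z_k,Rs_k)$ has tilt $O(N_k)$, because it approximates these sheets. So Lemma \ref{blowup} applies at $z_k$ and scale $s_k$. The limit is a cone with vertex at the origin, and by the hypothesis of (R) its blow-down is the model. Hence it is the model. This proves (R), with $p_k'$ the image of $z_k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{flatthm}]
By Lemma \ref{structure}(a) it suffices to show that $Z=\emptyset$. Suppose $z_0\in Z$.

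By Lemma \ref{contract} and induction, $b(z,s)\le2^{-i}\delta$ whenever $z\in Z$ and $B_{K^is}(z)\subset U$. After rescaling, there is therefore $\beta\in(0,1)$ such that $b(z,s)\le C\delta s^\beta$ for $z\in Z\cap B_1(z_0)$ and $s\le1$. Take $P(z_0,1)$ horizontal. Then all the planes $P(z,s)$ near $z_0$ have tilt at most $C\delta$.

By \eqref{fiber} and Lemma \ref{structure}, $V$ is near $z_0$ the sum of the graphs of Lipschitz functions $u_1\le\dots\le u_q$. They agree on $\pi Z$ and are smooth elsewhere. With $d=\dist(\cdot,\pi Z)$,
\[
h:=u_q-u_1\le Cd^{1+\beta},\qquad|D^2u_j|\le Cd^{\beta-1}.
\]
If $h\equiv0$ near $\pi z_0$, then $u_1$ is a Lipschitz weak solution of $\dv Df(Du)=0$ there. It is then smooth, which contradicts $z_0\in Z$.

So there is a disc $D$ near $\pi z_0$ on which $h>0$, and which has a zero $p$ of $h$ on its boundary. By the strong maximum principle, $p\in\pi Z$. Let $\rho$ be the distance to $\partial D$. In $D$ the function $h$ solves a uniformly elliptic equation
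\[
a^{il}D_{il}h+b^iD_ih=0,\qquad|b|\le C\rho^{\beta-1}.
\]
The function $\rho+\rho^{1+\beta/2}$ is a strict subsolution near $\partial D$. Comparison gives $h\ge c\rho$ there. This contradicts $h\le C|x'-p|^{1+\beta}$.
\end{proof}

\section{The Minimum Distance Theorem}

From now on, a \emph{limit} means a varifold limit $W$ of a locally mass-bounded sequence $V_k\in\St_\alpha(F_k)$ with $[F_k]\to0$. By Lemma \ref{cpt} it is stationary and integral. By a diagonal argument, its tangent cones, at points or at infinity, are again limits.

For $\theta\in\{\frac12,1,\frac32,\dots\}$ consider the following statement.
\begin{itemize}
\item[($H_\theta$)] No book of density at most $\theta$ is a limit. If a hyperplane of multiplicity at most $\theta$ is a limit, then the convergence is smooth.
\end{itemize}
The statement ($H_{1/2}$) is vacuous. In this section and the next we assume ($H_{\theta-1/2}$) and prove ($H_\theta$).

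\begin{lemma}\label{limit}
Let $W$ be a limit. On the open set where its density is less than $\theta$, $W$ belongs to $\Wi_\alpha$, and the convergence is smooth on $\reg W$.
\end{lemma}

\begin{proof}
No tangent cone at a point $x$ of this set is a book, by ($H_{\theta-1/2}$).

Suppose that some tangent cone at $x$ is a multiple of a hyperplane. If $x_k\to x$ and $r_{V_k}(x_k)\to0$, we could rescale about $x$ by factors tending to $0$ slowly and contradict ($H_{\theta-1/2}$). So the convergence is smooth near $x$, and $x\in\reg W$.

It follows that ($\St2$) passes to the limit. Finally, at a point where $\spt W$ is a union of $C^{1,\alpha}$ hypersurfaces-with-boundary, the tangent cone is a book or a multiple of a hyperplane. Such a point is therefore regular.
\end{proof}

\begin{lemma}\label{rigid}
Let $W$ be a limit in $\R^{n+1}$. Suppose that it has a tangent cone ${\mathbf C}$ at infinity of density $\theta$, which is a book or a multiple of a hyperplane. Then one of the following holds.
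\begin{itemize}
\item[(i)] $W$ is a translate of ${\mathbf C}$.
\item[(ii)] ${\mathbf C}$ is a multiple of a hyperplane, $W$ is a sum of parallel hyperplanes, and the convergence to $W$ is smooth.
\end{itemize}
\end{lemma}

\begin{proof}
If $W$ has a point of density $\theta$, then by the monotonicity formula for the area it is a cone about that point, and (i) holds.

Otherwise $W\in\Wi_\alpha$, by Lemma \ref{limit}. By Theorem \ref{wick}, ${\mathbf C}$ is not a book, and the rescalings of $W$ converge to it smoothly. So $r_W\equiv\infty$, and $W$ is a sum of parallel hyperplanes. Lemma \ref{limit} gives the smooth convergence.
\end{proof}

\begin{proposition}\label{nobook}
No book of density $\theta$ is a limit.
\end{proposition}

\begin{proof}
Suppose $V_k\to\bB$. After rescaling, we may assume that the convergence holds on all bounded sets. The pages have multiplicity less than $\theta$, so by Lemma \ref{limit} the convergence is smooth away from the axis. We are thus in Case A of Section \ref{production}.

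Let $p_k$ and $s_k$ be as in (R). The rescalings of $V_k$ about $p_k$ by $s_k$ have locally bounded mass. They subconverge to a limit whose tangent cone at infinity is $\bB$. By Lemma \ref{rigid} this limit is a translate of $\bB$, and by Lemma \ref{limit} the convergence is smooth off its axis.

So (R) holds. Proposition \ref{produce} gives a classical singularity of $V_k$, contrary to ($\St3$).
\end{proof}

\section{The Sheeting Theorem}

\begin{proposition}
Suppose that $\theta=q$ is an integer and that $V_k\to q|P|$ for a hyperplane $P$. Then the convergence is smooth.
\end{proposition}

\begin{proof}
The statement is local, so after rescaling we may assume that $0\in P$ and that the convergence holds on all bounded sets. Let $\delta$ be as in Theorem \ref{flatthm}. By that theorem it suffices to show that $V_k$ has property $(\mathrm F_\delta)$ in $B_1(0)$ for large $k$.

Call $B_s(x)$ \emph{bad} if $x\in\spt V_k\cap B_3(0)$, $r_{V_k}(x)<s\le1$, and the ball is not $\delta$-flat. The radii of bad balls tend to $0$ uniformly. Suppose that there are bad balls centered in $B_1(0)$ for infinitely many $k$.

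Start from one such ball $B_s(x)$. Whenever possible, replace it by a bad ball of radius greater than $2s$ centered within $\sqrt s$ of $x$. The radii at least double, so the process stops, and the total displacement tends to $0$. We arrive at bad balls $B_{s_k}(x_k)$ such that no bad ball of radius greater than $2s_k$ is centered within $\sqrt{s_k}$ of $x_k$.

Rescale $B_{s_k}(x_k)$ to $B_1(0)$. The balls $B_s(0)$ with $2<s\le1/s_k$ are then $\delta$-flat, so a subsequence converges to a limit $W$ in $\R^{n+1}$. By \eqref{usc}, every ball $B_s(x)$ with $x\in\spt W$ and $s>\max\{2,r_W(x)\}$ is $\delta$-flat for $W$.

Let ${\mathbf C}$ be a tangent cone of $W$ at infinity. By \eqref{usc} again, ${\mathbf C}$ has property $(\mathrm F_\delta)$ in $\R^{n+1}$. Its density at $0$ lies in $[q-\frac14,q+\frac14]$. By Proposition \ref{nobook} and ($H_{\theta-1/2}$), none of its tangent cones is a book. So it has no classical singularities.

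Theorem \ref{flatthm}, applied with the area integrand, shows that ${\mathbf C}$ is smooth. It is therefore a hyperplane of multiplicity exactly $q$, and Lemma \ref{rigid} applies to $W$.

In case (i), $W={\mathbf C}$ because $0\in\spt W$. Then $B_{s_k}(x_k)$ is $\delta$-flat for large $k$. In case (ii), $r_{V_k}(x_k)/s_k\to\infty$. Either conclusion contradicts the fact that $B_{s_k}(x_k)$ is bad.
\end{proof}

This completes the induction, so ($H_\theta$) holds for every $\theta$.

\begin{proof}[Proofs of Theorems \ref{sheet} and \ref{mind}]
Argue by contradiction, with $\eps\to0$. By Lemma \ref{cpt} and the constancy theorem, the limit is a multiple of a hyperplane in the first case and a book in the second. Now apply ($H_\theta$). The linear bound in Theorem \ref{sheet} follows from interior estimates for the equation $\dv Df(Du_j)=0$.
\end{proof}

\section{The Regularity and Compactness Theorem}

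By Lemma \ref{limit}, now valid for every $\theta$, every limit belongs to $\Wi_\alpha$, and the convergence is smooth on its regular part. Part (a) of Theorem \ref{main} follows at once by contradiction, since for $n\le6$ every limit is smooth.

\begin{lemma}\label{ratios}
Let $n\le7$ and $\Lambda<\infty$. There are $\eps>0$ and $\Lambda'<\infty$ such that, if $[F]\le\eps$ and $V\in\St_\alpha(F)$ has mass at most $\Lambda$ in $B_2(0)$, then
\[
\|V\|(B_r(x))\le\Lambda'\omega_nr^n\qquad\text{for }|x|\le3/2,\ r\le1/4 .
\]
\end{lemma}

\begin{proof}
By Theorem \ref{wick}, cones in $\Wi_\alpha$ have smooth links. By the {\L}ojasiewicz--Simon inequality \cite{Si3}, area is locally constant on the separable space of closed embedded minimal hypersurfaces of the sphere. So these cones have only countably many densities. Choose $\Lambda'>4^n\Lambda/\omega_n$ different from all of them.

Suppose the lemma fails for a sequence $V_k$ with $[F_k]\to0$, at points $x_k$. Let $r_k$ be the supremum of the radii $r\le1/4$ at which the inequality fails at $x_k$. The monotonicity formula for a limit of the $V_k$ shows that $r_k\to0$.

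Rescale about $x_k$ by $r_k$. We obtain a limit whose mass ratio about $0$ is at least $\Lambda'$ for the closed unit ball, and at most $\Lambda'$ for all larger balls. By monotonicity, its tangent cones at infinity have density $\Lambda'$. They belong to $\Wi_\alpha$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(b) and (c)]
By Lemma \ref{ratios} or by hypothesis, the mass ratios of $V$ near $\overline B_1(0)$ are bounded. Let $n\ge7$ and $a=n-7+\gamma$.

We claim that there are $\eps,\rho_0>0$ with the following property. For every ball $B_R(x)$ whose double lies in the region where the mass ratios are bounded, the set $\{r_V\le\rho_0R\}\cap B_R(x)$ is covered by finitely many balls that meet it, whose radii $r_i$ satisfy
\[
\rho_0R\le r_i\le R/8,\qquad\sum r_i^a\le R^a/2 .
\]
If not, rescale a sequence of counterexamples with $\eps=\rho_0=1/k$ so that $B_R(x)=B_1(0)$, and let $W$ be a limit. The compact set $\sing W\cap\overline B_1(0)$ is $\Ha^a$-null. So it has a finite open cover by balls with $r_i\le1/8$ and $\sum r_i^a\le1/2$. Outside this cover, $r_{V_k}$ is bounded below. This is a contradiction.

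Cover $B_1(0)$ by boundedly many small balls. Apply the claim to each of them, and then repeatedly to each resulting ball, as long as its radius is at least $\rho/\rho_0$. We obtain a cover of $\{r_V\le\rho\}\cap B_1(0)$ by balls of radii comparable to $\rho$, with $\sum r_i^a\le C$. This proves (b).

For (c), let $V_k\to V$, with $F$ fixed. The limit is $F$-stationary. If $n\le6$, the convergence is smooth by (a). If $n\ge7$, then by (b) and a diagonal argument a subsequence converges smoothly in $B_1(0)$ outside a closed set of dimension at most $a<n-1$. This set has $\|V\|$-measure zero, by the bound on mass ratios. So $V$ is integral and satisfies ($\St3$).

At a point of $\reg V$, Theorem \ref{sheet} applies to $V_k$ at a small fixed scale, provided $\eps$ is small in terms of the bound on mass ratios. Hence the convergence is smooth on all of $\reg V$, and ($\St2$) passes to the limit.
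\end{proof}

\noindent{\bf Remark.} The restriction $n\le7$ in Lemma \ref{ratios} served only to find a large number that is not the density of a cone in $\Wi_\alpha$. In any dimension where such numbers exist, the hypothesis on mass ratios can be dropped from Theorem \ref{main}.

\end{document}
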